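# Alexander's braiding theorem in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed oriented smooth $n$-dimensional submanifold of $S^{n+2}$ is isotopic to a braid about $S^n$. The associated branched covering can be taken to be simple, with smoothly embedded branch locus. This answers a question of Etnyre and Furukawa in every dimension. The same proof shows that every closed stably parallelizable $n$-manifold, for instance $\mathbb{RP}^7$ or any exotic sphere, is a simple cover of $S^n$ branched along a smooth oriented submanifold.

## 1. Introduction

All manifolds, maps and isotopies are smooth. Identify the complement of the circle $\{y'=0\}$ in $S^{n+2}\subset\mathbb R^{n+1}\times\mathbb C$ with $S^n\times\mathbb C$ by $(y',z')\mapsto (y'/|y'|,\,z'/|y'|)$. Let $p$ be the projection to $S^n$. Following Etnyre and Furukawa [EF], a closed oriented submanifold $M^n\subset S^n\times \mathbb C$ is *braided about* $S^n$ if $p|_M$ is a branched covering whose branch locus is a smooth submanifold. They ask whether every embedding can be isotoped into this position [EF, Question 1.25], and record the case $n=3$ as a conjecture [EF, §3.1].

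**Previous results.** The answer is yes for $n=1$ by Alexander [A2], and for $n=2$ by Viro and Kamada [K]. Hilden, Lozano and Montesinos [HLM] showed that every closed oriented 3-manifold has some braided embedding. Kolay [Ko] proved a piecewise linear version for $n=3$, in which the branch set may be a graph. To my knowledge the smooth problem was open for all $n\ge3$. For $n\ge4$ it was open even with singular branch sets allowed.

The smoothness of the branch locus is a separate problem. Every closed oriented PL manifold is a cover of the sphere branched along a subcomplex [A1]. The subcomplex can be taken to be a submanifold in dimension 3 (Hilden, U. Hirsch, Montesinos) and in dimension 4 (Iori and Piergallini [IP]), but not in general (Berstein and Edmonds [BE]). I know of no general existence theorem in dimensions $n\geq5$. For example, Little proved that $\mathbb{RP}^n$ can be a cover of $S^n$ branched along an oriented submanifold only if $n=1,3,7$, and the case $n=7$ is listed as open in [EF, §3.2].

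**Theorem A.** *Let $n\ge3$. Every closed oriented submanifold $M^n\subset S^{n+2}$ is isotopic to one in $S^n\times\mathbb C$ for which $p\colon M\to S^n$ is an orientation-preserving simple branched covering, branched along a closed oriented smoothly embedded submanifold.*

In particular, a closed orientable $n$-manifold can be braided about $S^n$ if and only if it embeds in $S^{n+2}$. This answers [EF, Question 1.23] for spheres.

**Theorem B.** *Let $n\geq 3$. Every closed stably parallelizable $n$-manifold is a simple cover of $S^n$ branched along a closed oriented smoothly embedded submanifold. Conversely, if $H^2(M;\mathbb Z)=0$ and $M$ is a smooth cover of $S^n$ branched along an orientable submanifold, then $M$ is stably parallelizable.*

Since $\mathbb{RP}^7$ is parallelizable, this settles Little's remaining case.

Because the branch locus in Theorem A is again a submanifold of codimension two, the theorem can be iterated. This carries out in all dimensions the approach to contact embeddings proposed in [EF].

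**Corollary C.** *For odd $n$, every closed oriented $M^n\subset S^{n+2}$ is isotopic to a positive contact submanifold of the standard contact sphere on which the standard open book of $S^{n+2}$ restricts to an open book.*

Contact representatives alone can also be obtained from the $h$-principles of [CPP] and [HH].

**Method.** We first braid $M$ so that the branch locus is a union of embedded spheres, which may cross each other (§§4–5). We can arrange ramification of arbitrarily high order along these spheres. We then remove the crossings using a four-dimensional local model (§3). Each use of the model roughly halves the ramification order, and we start high enough to end at order two.

Sections 4 and 5 use ideas from Alexander's trick, Markov stabilization, wrinkling [EM] and Wilson's plugs [W]. Cancelling crossings in pairs with the help of spare sheets is an idea from [IP], although our construction is different.

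Besides standard differential topology, we use the following results.

* **Compression theorem** [RS]. A compact submanifold $M\subset Y\times\mathbb R$ with a nowhere zero normal field and $\dim Y>\dim M$ is isotopic to one whose projection to $Y$ is an immersion.
* **Hirsch's theorem** [H]. A stably parallelizable $n$-manifold immerses in $\mathbb R^{n+1}$.
* **The $s$-cobordism theorem**, with $\mathrm{Wh}(\mathbb Z)=0$ [M]. A relative $h$-cobordism of dimension at least 6 with fundamental group $\mathbb Z$ is a product, extending the given product structure on its side boundary.
* **Braided surfaces** [R, K]. A simple braided surface of degree $d$ over a disc is determined up to isotopy rel boundary by its boundary and its sequence of braid monodromies. It is obtained by joining $d$ parallel discs in $S^3$ by the corresponding half-twisted bands and pushing into the 4-ball.

## 2. Braids, models and tubes

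Let $Y$ be an oriented manifold and $X\subset Y\times\mathbb C$ a compact oriented neat submanifold of codimension two. A point of $X$ is *positive* (*negative*) if $d(p|_X)$ is there an orientation-preserving (reversing) isomorphism. It is a *ramification point of order* $k\ge2$ if near it $X$ has an equation
$$(z-c(y))^k=h(y),\tag{1}$$
where $c,h$ are smooth complex functions and $h$ is a submersion vanishing at the point. The germs of $c$ and $h$ are determined by $X$, since (1) is the monic equation of the nearby points of the fibre.

We call $X$ a *braid* if every point is positive or a ramification point. Near a ramification point $p$ has the form $(x,\zeta)\mapsto(x,\zeta^k)$. So $p$ immerses the ramification locus, and $h$ co-orients the image. An unramified braid is the same thing as a map from $Y$ to a configuration space of $\mathbb C$.

**Lemma 1.** *If a diffeomorphism $f$ of a ball, fixed on the boundary, carries a submanifold $X$ of positive codimension to $X'$, then $X$ and $X'$ are ambient isotopic rel boundary.*

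*Proof.* The map $f$ is isotopic rel boundary to a diffeomorphism $f_0$ supported in a small ball missing $X$. Then $ff_0^{-1}$ is isotopic to the identity and carries $X$ to $X'$. ∎

**The model surfaces.** Fix $k\ge2$, put $d=2k-1$, and let $\Delta\subset\mathbb C$ be a large round disc. Over the disc $\{|h|\le2\}$ consider the braid of degree $d$
$$F_*=\{z^k=h\}\cup\{z=3\}\cup\dots\cup\{z=k+1\}.$$
Let $\mathbf z$ be its fibre over $h=1$. Number the points of $\mathbf z$ by listing the roots of unity consecutively, ending at $1$, and then $3,\dots,k+1$. Let $\sigma_1,\dots,\sigma_{d-1}$ be the half twists along the segments joining consecutive points, and set
$$\delta_1=\sigma_1\cdots\sigma_{k-1},\qquad \delta_2=\sigma_k\cdots\sigma_{d-1},\qquad \delta=\delta_1\delta_2,\qquad \Gamma=\langle\delta_1,\delta_2\rangle .$$
We choose the direction of the numbering so that $F_*$ has monodromy $\delta_1$. Since $\delta\sigma_i\delta^{-1}=\sigma_{i+1}$,
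$$\delta^{k-1}\delta_1\delta^{1-k}=\delta_2,\qquad \rho:=\delta\delta_1\delta^{-1}=\sigma_2\cdots\sigma_k\in\Gamma.\tag{2}$$

Let $F_k^\pm\subset D\times\Delta$ be a braid over a 2-disc $D$ of the following form. There are two disjoint subdiscs, each with a coordinate $h$, over which it equals $F_*$. The first coordinate is positively oriented, and the second has orientation $\pm$. The braid is unramified elsewhere, and along a simple arc joining the two points $h=1$ it traces out $\delta^{k-1}$. Its two monodromies are thus $\delta_1$ and $\delta_2^{\pm1}$.

**Lemma 2.** *(a) $F_k^\pm$ is an unknotted disc in $D\times\Delta$.*

*(b) The surface $\{z^d=h\}\subset\{|h|\le1,\ |z|\le2\}$ is isotopic rel boundary to a braid that is a rescaled copy of $F_k^+$ over a subdisc and is unramified elsewhere.*

*Proof.* The usual Morsification of $z^k=h$ has monodromy sequence $(\sigma_1,\dots,\sigma_{k-1})$. So $F_k^\pm$ perturbs to a simple braided surface with one band $\sigma_i^{\pm1}$ for each $i$. This is an embedded disc in $S^3$ pushed inwards, which proves (a). Both $F_k^+$ and $\{z^d=h\}$ perturb to the surface with sequence $(\sigma_1,\dots,\sigma_{d-1})$, which proves (b). ∎

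Let $F\subset D\times\Delta$ be a braid. A *tube of type $F$* for $M\subset S^n\times\mathbb C$ is an embedding $C\times D\times\Delta\to S^n\times\mathbb C$, with $C$ a closed $(n-2)$-manifold, that covers an embedding $C\times D\to S^n$, is complex affine on each copy of $\Delta$, and pulls $M$ back to $C\times F$.

Theorem A follows from the next two propositions.

**Proposition I.** *Given $M^n\subset S^{n+2}$ closed and oriented, $n\geq 3$, there is an $m$ with the following property. For all $k_1,\dots,k_m\ge2$, $M$ is isotopic to a braid whose ramification points lie in disjoint tubes $T_1,\dots,T_m$, where $T_j$ has type $F^-_{k_j}$.*

**Proposition II.** *If $k_j=2^{m-j}+1$, such a braid is isotopic to a braid whose ramification points all have order two and whose ramification locus is embedded by $p$.*

## 3. Separating branch loci

Let $Q=D\times D$. Let $X_1,X_2\subset Q\times\Delta$ be the pullbacks of $F_k^+$ by the first projection and of $F_k^-$ by the second. We regard them as lying in two separate copies of $Q\times\Delta$. Their branch loci cross in four points.

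**Lemma 3.** *Each $X_\nu$ is isotopic, rel the boundary of $Q\times\Delta$, to a braid $X_\nu'$, such that all ramification points have order $k$ and $p$ embeds the two ramification loci with disjoint images.*

*Proof.* We extend both braids over a trivial cobordism $W$ starting at $Q$, in which the crossings cancel in pairs. We then show that the extensions are products.

**Step 1: 1-handles.** Let $q_{ij}\in Q$ be the product of the $i$-th branch point of $F_k^+$ and the $j$-th branch point of $F_k^-$. Near $q_{ij}$ there are coordinates $(h_1,h_2)$ in which $X_\nu$ is the pullback of $F_*$ by $h_\nu$. The coordinates at $q_{i1}$ and $q_{i2}$ have opposite orientations.

Put $D^4=\{|h_1|^2+|h_2|^2\le2\}$. For $i=1,2$, attach a 1-handle $I\times D^4$ to the top of $Q\times[0,1]$, using these coordinates at $q_{i1}$ and $q_{i2}$. The result $W_1$ is orientable. Extend $X_\nu\times[0,1]$ over each handle as the pullback of $F_*$ by $h_\nu$. On $I\times\partial D^4$ the sets $\{h_1=0\}$ and $\{h_2=0\}$ are disjoint. So the two branch loci are disjoint on the top of $W_1$.

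**Step 2: 2-handles.** Consider paths in $D$ that avoid the two branch points and run from one point $h=1$ to the same or the other such point. For each choice of endpoints, the braids traced out by $F_k^\pm$ along these paths are exactly the elements of $\Gamma$, because $\delta^{k-1}\in\Gamma$.

The complement of both branch loci in $Q$ is the product of two such punctured discs. By (2), we can therefore close up the arc $I\times\{(1,1)\}$ on the $i$-th handle by a path along which *both* $X_1$ and $X_2$ trace out $\rho$. Push this path radially off the attaching balls. By general position we obtain disjoint embedded circles $\gamma_1,\gamma_2$ in the top of $W_1$, missing the branch loci. The circle $\gamma_i$ runs once over the $i$-th handle and misses the other.

Attach 2-handles $D^2\times D^3$ along $\gamma_1,\gamma_2$, with any framings. They cancel the 1-handles, so the result $W$ is diffeomorphic to $Q\times[0,1]$ relative to its bottom and side. Fix such a diffeomorphism.

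Let $\Delta'\subset\Delta$ be a disc neighbourhood of the segments joining the points numbered $2,\dots,k+1$. After a homotopy we may assume that over $\gamma_i\times D^3$ each braid is pulled back from a loop of configurations which is constant along the 1-handle and moves only the points in $\Delta'$. Inside $\Delta'$ this loop is freely homotopic to the boundary loop of $z^k=h$. So it extends over $D^2$ as a braid with a single ramification point, of order $k$, the points outside $\Delta'$ staying fixed. Place the branch point at different positions in $D^2$ for $\nu=1$ and $\nu=2$, and take the product with $D^3$.

We obtain braids $\mathcal X_\nu\subset W\times\Delta$. Let $X_\nu'$ be their restrictions to the top of $W$, identified with $Q$. They have the required ramification loci. It remains to show that $X_\nu'$ is isotopic to $X_\nu$. The argument is the same for both values of $\nu$, so we drop the index.

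**Step 3: $\mathcal X$ is a product.** Over each 1-handle of $W$ lie $k$ 1-handles of $\mathcal X$. One, $e_0$, contains the sheets $1,\dots,k$. The others, $e_{k+1},\dots,e_d$, are single sheets. Over the corresponding 2-handle lie $k$ 2-handles, one for each cycle of the permutation of $\rho$:

* the cycle $\{1\}$ gives a handle running once over $e_0$;
* the cycle $\{2,\dots,k+1\}$ gives a handle running $k-1$ times over $e_0$ and once over $e_{k+1}$;
* each cycle $\{j\}$ with $j\ge k+2$ gives a handle running once over $e_j$.

These are geometric counts. Cancel $e_{k+1},\dots,e_d$ first, and then $e_0$. Thus $\mathcal X\cong X\times[0,1]$ relative to its bottom and side.

**Step 4: the exterior is a product.** Let $E$ be the exterior of $\mathcal X$ in $W\times\Delta$. It is a 7-dimensional relative cobordism between the exteriors $E_0$ of $X$ and $E'$ of $X'$. The product structures on $W$ and $\mathcal X$ give one on its side boundary. By Lemma 2(a), $\pi_1E_0=\mathbb Z$.

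We claim that $E_0\to E$ is a homotopy equivalence. Let $x_1,\dots,x_d$ be the standard generators of $\pi_1(\Delta\setminus\mathbf z)$, and let $Z$ be the complement of $F_*$. As $F_*$ is a split union of $k$ unknotted discs, $Z$ has the homotopy type of a wedge of $k$ circles, with
$$\pi_1Z=\langle x_1,\dots,x_d\mid x_1=\dots=x_k\rangle .$$
Up to homotopy, each 1-handle adds $I\times Z$ to $E_0$ along $\partial I\times Z$.

Let $\Theta=\Delta\setminus(\operatorname{int}\Delta'\cup\mathbf z)$. Its fundamental group is free on $x_1,\ x_2\cdots x_{k+1},\ x_{k+2},\dots,x_d$. The images of these elements in $\pi_1Z$ are
$$x_1,\quad x_1^{k-1}x_{k+1},\quad x_{k+2},\dots,x_d,$$
which form a basis. So $\Theta\to Z$ is a homotopy equivalence, and we may replace $I\times Z$ by $I\times\Theta$.

Over the core of a 2-handle, the part of the braid in $D^2\times\Delta'$ is an unknotted disc. Its complement deformation retracts into $\partial(D^2\times\Delta')$. Hence, up to homotopy, the 2-handle adds $D^2\times\Theta$ along $\gamma_i\times\Theta$. The attaching map is the identity on $I\times\Theta$ and sends the rest of $\gamma_i\times\Theta$ into $E_0$. Collapsing $D^2\times\Theta$ from its free face $I\times\Theta$ proves the claim.

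Next, $E'\to E$ is an isomorphism on $\pi_1$. To see this, build $E$ from the top down and apply van Kampen's theorem. Over a 2-handle we attach a piece $Z'\times D^3$ along $Z'\times S^2$, with $Z'$ connected. Over a 1-handle we attach $I\times Z\times D^2$ along $I\times\big((Z\times S^1)\cup(Z_\partial\times D^2)\big)$, where $Z_\partial$ is the part of $Z$ over the boundary circle. In both cases the attaching region includes into the piece by an isomorphism on $\pi_1$.

By duality $E$ is a relative $h$-cobordism, and by the $s$-cobordism theorem it is a product. Thus $(W\times\Delta,\mathcal X)\cong(Q\times\Delta,X)\times[0,1]$. At the top this gives a diffeomorphism $(Q\times\Delta,X)\to(Q\times\Delta,X')$ fixed on the boundary. Apply Lemma 1. ∎

**Proof of Proposition II.** We arrange by induction on $j$, changing $M$ only inside $T_1\cup\dots\cup T_j$, that the ramification locus in these tubes has order $k_j$ and is embedded by $p$. For $j=1$ this already holds. For $j=m$ it is the proposition.

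Suppose it holds for $j-1$. Write $k=k_j$, so that $k_{j-1}=2k-1=d$. Let $B$ be the embedded image of the ramification locus in $T_1\cup\dots\cup T_{j-1}$. The germs in (1) define functions $c,h$ near $B$. For small $\epsilon$, the set $\{|h|\le\epsilon,\ |z-c|\le2\epsilon^{1/d}\}$ is a tube of type $\{z^d=h\}$ inside $T_1\cup\dots\cup T_{j-1}$. Apply Lemma 2(b) to its cross-section. This part of the ramification locus now lies in a tube $T$ of type $F_k^+$, disjoint from $T_j$.

The bases of $T$ and $T_j$ are subsets $B\times D$ and $C\times D$ of $S^n$. On their compact intersection, the two projections define a map to $D\times D$. Choose small discs $D_1,D_2\subset\operatorname{int}D$ such that $D_1\times D_2$ consists of regular values. Its preimage is a product $\Sigma\times D_1\times D_2$, with $\Sigma$ a closed $(n-4)$-manifold, possibly empty.

Isotope the two cross-sections by diffeomorphisms of $D$, fixed near $\partial D$, so that they are $F_k^+$ over $D_1$ and $F_k^-$ over $D_2$, and are unramified elsewhere. The branch loci of $T$ and $T_j$ now meet only inside $\Sigma\times D_1\times D_2$. Over this set the two tubes meet $M$ in $\Sigma\times X_1$ and $\Sigma\times X_2$. Replace these by $\Sigma\times X_1'$ and $\Sigma\times X_2'$. By Lemma 3 this is an isotopy supported in the two disjoint tubes, and it completes the inductive step. ∎

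## 4. Confining the non-positive points to boxes

Write $z=t+iu$. We call $t$ the *level* and $u$ the *height*, and put $\pi=(p,t)\colon M\to S^n\times\mathbb R$. Call $M$ *compressed* if $\pi$ is an immersion. A closed oriented $M^n\subset S^{n+2}$ has trivial normal bundle and generically misses a circle. By the compression theorem we may assume it is compressed.

A point of $M$ is:

* *bad* if it is not positive;
* *double* if another point of $M$ has the same image under $\pi$;
* *visible* if it is the highest or the lowest of the points with its image under $\pi$;
* *critical* if it is a critical point of $t|_M$.

The bad set and the double set are compact. A critical point is either positive or negative. Changing $u$ arbitrarily on a compact set of non-double points does not change the isotopy class.

**The ribbon.** Let $e=\partial_t$. Co-orient the immersion $\pi$ so that the positive points are those where $e$ is positively transverse. Choose a positively transverse field $w$ along $\pi$, and let $\hat\pi(x,v)=\exp(vw(x))$ in the product metric. For small $v_0$, the map $(\hat\pi,u)$ embeds the *ribbon* $\hat M=M\times(-v_0,v_0)$ in $S^n\times\mathbb C$, and $\hat\pi$ is a local diffeomorphism. Pull $e$ and $t$ back to $\hat M$. An isotopy of the zero section inside $\hat M$ is an isotopy through compressed submanifolds.

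Write $e=a\,\partial_v+\xi$, with $\xi$ tangent to the slices $M\times\{v\}$. The sign of a point of the graph $v=-\psi(x)$ is the sign of
$$a+\xi\psi.\tag{3}$$
Away from critical points we can choose $w$ *horizontal*, meaning $dt(w)=0$. There $t$ is independent of $v$, so $\xi t=1$ and passing to a graph does not change the function $t|_M$.

**Lemma 4.** *$M$ is isotopic to a compressed submanifold all of whose double points are positive.*

*Proof.* We work with hypersurfaces $L\subset\hat M$ isotopic to the zero section. Let $N(L)$ be the bad set, and define the *shadow*
$$\mathrm{Sh}(L)=\{x\in\hat M:\ \hat\pi(x)=\hat\pi(x')\text{ for some }x'\in L,\ x'\ne x\}.$$
We need $N(L)\cap\mathrm{Sh}(L)=\emptyset$. Since $\hat\pi$ is locally injective, $\mathrm{Sh}(L)$ is closed. For the same reason, a compact set missing $\mathrm{Sh}(L)$ also misses $\mathrm{Sh}(L')$ whenever $L'$ lies in a small enough neighbourhood of $L$.

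Cover a neighbourhood of the zero section by finitely many compact sets $K$, each in the interior of a set $P\subset\hat M$ that $\hat\pi$ identifies with a ball times an interval of levels. It suffices to show, for one $K$, that $L$ is isotopic to some $L'$ with
$$N(L')\cap\mathrm{Sh}(L')\cap K=\emptyset,$$
where $L'$ and $N(L')$ lie in prescribed neighbourhoods of $L$ and $N(L)$. Sufficiently small changes of this kind preserve what was achieved on the earlier sets.

By jet transversality we may assume that $L$ has only finite-order tangencies with the flow lines of $e$. Then $p|_L$ is finite-to-one, so $\mathrm{Sh}(L)$ meets each $t$-segment of $P$ in a finite set. From now on we change $L$ only inside $P$. This does not change $\mathrm{Sh}(L)\cap P$.

Choose a function $\phi(y,t)$, uniformly close to $t$ and equal to $t$ outside a smaller box $P'\subset\operatorname{int}P$, such that
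$$\phi_t\ge0\ \text{ everywhere},\qquad \phi_t=0\ \text{ on }\mathrm{Sh}(L)\cap K .$$
To find it, choose for each $y$ such a function of $t$ that is locally constant near the finite set in question. It also works for nearby $y$. Patch these functions by a partition of unity in $y$. Put $\Phi(y,t)=(y,\phi(y,t))$.

Write $L=\{G=0\}$, with $0$ a regular value and $G_t>0$ exactly at the positive points. Let $\chi$ be supported in $\operatorname{int}P$ and equal to $1$ near $P'$. By Sard's theorem, after adding a small multiple of $\chi$ to $G$, we may assume that $0$ is a regular value of $G\circ\Phi$. The linear homotopy from the identity to $\Phi$ consists of diffeomorphisms except at its endpoint. So $0$ is a regular value throughout, and $\{G\circ\Phi=0\}$ is isotopic to $L$. For small $\eta>0$, so is
$$L'=\{G'=0\},\qquad G'=G\circ\Phi+\eta\chi t .$$

On $P'$ we have $G'_t=\phi_t\cdot(G_t\circ\Phi)+\eta$, which is positive on $\mathrm{Sh}(L)\cap K$. At a bad point $x\in L'\cap P'$ we have $G_t(\Phi x)<0$ and $G(\Phi x)=O(\eta)$, so $x$ is close to $N(L)$. Outside $P'$, the function $G'$ is $C^1$-close to $G$. Thus $L'$ has the required properties. ∎

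**Lemma 5.** *$M$ is isotopic to a compressed submanifold with no negative critical points, all of whose bad points are visible.*

*Proof.* Start from Lemma 4, and perturb so that $t|_M$ is Morse with distinct critical values. We use three moves.

**(a) Reversing the sign of an extremum.** Let $q$ be a non-double nondegenerate local maximum at level $\ell$. Minima are treated symmetrically. Choose a ball $\Omega$ about $p(q)$ and a small $\epsilon>0$ so that over $\Omega\times[\ell-\epsilon,\ell+\epsilon]$ there is only the sheet through $q$. We may assume this sheet is $t=\ell-|y|^2$ at constant height.

Choose a section $O$ of $S^n\times\mathbb C$ with $\ell<t<\ell+\epsilon$. It should have the height of $q$ near $p(q)$, and be lower than all of $M$ outside $\Omega$. Let $t|_O$ have exactly two critical points: a minimum $\mathrm{const}+|y|^2$ over $p(q)$, and a nondegenerate maximum $q^*$ over another point of $\operatorname{int}\Omega$. Join $M$ to $O$ along the $t$-segment from $q$ by a thin round neck without critical points.

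The downward rays from $O$ miss $M$ and the interior of this segment. So $O$ bounds a ball disjoint from both, and the new submanifold is isotopic to $M$. It is compressed. The projection $p$ folds once along the neck, so $q$ has been replaced by a maximum $q^*$ of the opposite sign. The part of $O$ over $\Omega$ has no double points, nor does the neck. All new double points have levels in $(\ell,\ell+\epsilon)$, and at each of them $O$ is the lowest sheet.

**(b) Tilting.** Let $\alpha$ be a point or a compact arc of non-double, non-critical points, and take $w$ horizontal near it. Since $n\ge3$, a generic arc is nowhere tangent to $\xi$. We can then find a $C^0$-small $\psi$, supported near $\alpha$, with $\psi=0$ on $\alpha$ and $\xi\psi$ prescribed on $\alpha$. By (3), we can make $\alpha$ positive or negative at will, with no change near endpoints that already have the desired sign. This creates no double points and does not change $t|_M$.

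**(c) Cancelling.** Let $U\subset M$ be a connected open set of negative non-double points. Suppose it contains exactly two critical points, whose indices have opposite parity. We change $M$ in a compact subset of $U$ so that there it has no negative critical points and all its bad points are visible.

The two zeros of $\nabla t$ have opposite degrees. So $\nabla t$ can be changed on a compact set $K\subset U$ to a nowhere zero field $\zeta$.

*Claim.* For each $\epsilon>0$ there are finitely many disjoint compact $(n-1)$-discs transverse to $\zeta$, and a compactly supported function $\psi\colon U\to[0,\epsilon)$, such that off the discs $\psi$ is smooth, $\zeta\psi\ge0$, and $\zeta\psi\ge1$ on $K$.

Cover $K$ by finitely many compact sets lying in flow boxes, treat these in turn, and add the resulting functions. In a box with $\zeta=\partial/\partial x_1$, cover the compact set by lattice cubes of side $\lambda$. For each cube take a bump function with values in $[0,1]$, equal to $1$ on the cube and supported in the doubled cube. Integrate it in $x_1$, and reset the integral to zero across a disc $\{x_1=\mathrm{const}\}$ of radius $O(\lambda)$ lying beyond the doubled cube.

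The discs from earlier boxes are fixed, disjoint and transverse to $\zeta$. Hence there is a constant $C$ such that, for small $\lambda$, the cylinder of length $C\lambda$ beyond a doubled cube meets at most one of them, and does so within an $x_1$-interval of length less than $C\lambda/2$. So we can place the new discs in these cylinders, at distinct values of $x_1$, missing the earlier discs. Each point lies in a bounded number of the supports, so the sum of the integrals is $O(\lambda)$. This proves the claim.

Fix $\Lambda>\max_K|\zeta t|$ and put $s=t+\Lambda\psi$. Then $\zeta s>0$ off the discs, and $s$ is as close to $t$ as we wish. Take disjoint thin flow neighbourhoods of the discs, with coordinates $(x,r)$ and $\zeta=\partial_r$. Arrange that $\partial_ru>0$ on them.

Let $\varphi\colon M\to M$ be the identity outside these neighbourhoods. Inside them let $\varphi(x,r)=(x,f(x,r))$ be a standard wrinkle, mapping each $r$-segment to itself. This means that the open set $\{f_r<0\}$ contains the disc and meets each segment in a possibly empty interval, before and after which $f$ is strictly increasing. Smooth the jumps of $s$ inside $\{f_r<0\}$, and replace the embedding $(p,t,u)$ by
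$$(p\circ\varphi,\ s,\ u).$$

On compact subsets of $U$, a point is separated in level by a definite amount from every other point of $M$ with the same image under $p$. Take $s-t\circ\varphi$ smaller than half this amount. Two points with the same image under $(p\circ\varphi,s)$ then have the same image under $\varphi$. So they lie on one $r$-segment and have different heights. Also $\ker d\varphi\subset\mathbb R\zeta$, and $\zeta u>0$ wherever this kernel is nonzero. Hence the new map is an embedding. The same argument applies to the linear interpolation of $f$ and $s$, so it is isotopic to the old one.

The new embedding is positive on $U$ exactly where $f_r<0$, and $\zeta s>0$ at all other points of $U$. So it is compressed and has no negative critical points in $U$. A bad point on an $r$-segment is the first or the last point of that segment with its value of $f$. It is therefore visible. This completes move (c).

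**Applying the moves.** Work near each negative critical point $q$, in a neighbourhood consisting of negative non-double points. Choose these neighbourhoods, and the spheres $O$ added below, to lie in disjoint intervals of levels for different $q$. If $q$ is an extremum, remove it by (a). Otherwise we give it a partner $q'$ whose index has the opposite parity.

Follow a short ascending arc from $q$. Near its end, create by a small change of $t$ a cancelling pair consisting of a maximum and a point $q'$ of index $n-1$. Make the maximum positive by (a). Then $q$ and $q'$ are joined by an arc below the level of that maximum, so the arc consists of negative non-double points. Using a descending arc instead gives a partner of index $1$. One of these partners has the required parity unless $n$ is even and $q$ has odd index.

In that last case, first make the end of the ascending arc positive by (b). Create the cancelling pair in the positive region, and apply (a) to its maximum. This produces a negative maximum $q'$, of even index $n$. It is joined to $q$, through the neck, by an arc of non-double points. Perturb the arc so that its interior has no critical points, and make it entirely negative by (b).

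At this stage each bad point on an added sphere is lowest, and each other bad point is highest, among the points with its image under $\pi$. So all bad points are visible. Now apply (c) in a thin neighbourhood of each connecting arc. ∎

A *standard box* is a product $\Omega\times J\times H\subset S^n\times\mathbb R_t\times\mathbb R_u$ of a ball, a compact interval and a half-line, with the following description. After translating and positively rescaling $z$, and in suitable coordinates on $\Omega$,
$$\Omega=\{(x,v)\in\mathbb R^{n-1}\times\mathbb R:\ |x|\le3,\ |v|\le V+1\},\qquad J=[-1,1],$$
and $H$ is $[-1,\infty)$ or $(-\infty,1]$. The box meets $M$ exactly in
$$\{u=0,\ v=t+b(x,t)\},$$
where $|b|<V-2$, $b=0$ for $|x|\ge1$, and $b_t=0$ for $|t|\ge1/10$. This sheet is positive where $1+b_t>0$.

**Lemma 6.** *$M$ is isotopic to a submanifold whose bad points lie in finitely many standard boxes with disjoint intervals $J$.*

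*Proof.* Start from Lemma 5, and take $w$ horizontal near the bad set. Cover the bad set by finitely many small charts $D^{n-1}\times(\text{interval})$ of $M$ whose second coordinate is $t$. By visibility, we can take the charts and a number $v_1>0$ so small that $\hat\pi$ embeds each $\text{chart}\times[-v_1,v_1]$, and that over a neighbourhood of its image the sheet through the chart lies entirely above, or entirely below, all other sheets. This persists under $C^0$-small changes in the ribbon.

Choose functions $\chi_j\ge0$ supported in the interiors of the charts, such that $a+\sum\chi_j>0$ on the zero section. Let $\operatorname{saw}(t)\in[0,\epsilon)$ be $t$ modulo $\epsilon$. Choose numbers $c_j$ that are distinct modulo $\epsilon$, and put
$$\psi=\sum_j\chi_j\cdot\operatorname{saw}(t-c_j).$$
Then $\psi=O(\epsilon)$. Since $\xi t=1$ over the charts, away from the jumps the expression (3) equals $a+\sum\chi_j+O(\epsilon)$. This is positive for small $\epsilon$. The finitely many jumps occur at distinct levels. Smooth them inside short disjoint intervals of levels, and replace $M$ by the graph of $-\psi$.

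Consider one jump, at level $\ell$ in the $j$-th chart. The set $D^{n-1}\times\{\ell\}\times[-v_1,v_1]$ projects to a ball in $S^n$ with coordinates $(x,v)$. Over this ball and a short interval $[\ell_-,\ell_+]$ containing the smoothing in its interior, the sheet is a graph $v=g(x,t)$ with $|g|\ll v_1$. This holds because $\partial_x\psi$ is bounded independently of the length of the smoothing interval. After reversing $v$, positivity means $g_t>0$, and it holds near the boundary of the domain of $g$. The sheet is highest or lowest, so we may make its height constant, with no other part of $M$ on one side of it.

Any function with the same germ as $g$ along the boundary, and with values in $(-v_1,v_1)$, gives an isotopic submanifold. Choose the coordinate $x$ so that it ranges over $|x|\le4$ and $g_t>0$ for $|x|\ge1/2$. Pick small functions $b_\pm(x)$, supported in $|x|<1$, such that
$$g(x,\ell_-)<g(x,\ell)+b_-(x),\qquad g(x,\ell)+b_+(x)<g(x,\ell_+).$$
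For small $\eta$, replace $g$ on $\{|x|\le3,\ |t-\ell|\le\eta\}$ by $g(x,\ell)+(t-\ell)+b(x,t)$, where $b$ passes from $b_-$ to $b_+$ within $|t-\ell|<\eta/10$. The two inequalities allow us to extend this function, with positive $t$-derivative, to the original boundary germ. Subtracting $g(x,\ell)$ from $v$ and rescaling $v$ and $z$ by $1/\eta$ gives a standard box. ∎

## 5. Braiding a standard box

**Lemma 7.** *Suppose $M$ has a standard box with interval $J$, and let $k\ge2$. Then $M$ is isotopic to a submanifold obtained by replacing its part in the box by a piece with levels in $J$, all of whose points are positive except for the ramification points in one tube of type $F_k^-$.*

*Proof.* We treat $H=[-1,\infty)$. The other case is the same with the heights below reversed.

Choose $u_0$ so large that $M$ misses the closure in $S^{n+2}$ of $\{u\ge u_0\sqrt{1+t^2}\}$. This closure is a round ball. Its union with the box is a ball $\mathcal N$, which meets $M$ only in the sheet in the box. By Lemma 1 it suffices to find a replacement that differs from this sheet by a diffeomorphism of $\mathcal N$ fixed on the boundary.

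**The case $b=0$.** Here the sheet is $z=v$. We stabilize it so that the result misses the *wall*
$$\mathcal W=\{|x|\le1,\ |v|\le V,\ |t|\le1/10,\ u\geq -1\}.$$

Let $d=2k-1$. Add sections $z_2,\dots,z_d$ over all of $S^n$, at height $2u_0$. Take $z_3,\dots,z_d$ constant, with distinct real parts in $(1/4,1/2)$. Let $\operatorname{Re}z_2\in[-1/5,1/5]$ depend only on $(|x|,v)$ and be constant outside a compact subset of $\operatorname{int}\Omega$. For $|x|\le1$ require
$$\operatorname{Re}z_2=\tfrac15\ \text{ if }-V\le v\le-\tfrac12,\qquad \operatorname{Re}z_2=-\tfrac15\ \text{ if }\tfrac12\le v\le V .$$

We now change the $d$ sheets $v,z_2,\dots,z_d$ over $\{|x|\le2,\ |v|\le1/2\}$. The change depends only on $(|x|,v)$ and stays within $\{|t|<1,\ -1<u<3u_0\}$. We read braids by ordering the points according to their real parts.

For $|x|\le1$, the configurations at $v=-1/2$ and $v=1/2$ each have one point to the left of the strip $|t|\le1/10$ and $d-1$ points to its right. Join them by a braid $\beta$, independent of $x$, that avoids the strip. Any element of $\langle\sigma_2,\dots,\sigma_{d-1}\rangle$ can be used for $\beta$.

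It remains to fill the rectangle $\{1\le|x|\le2,\ |v|\le1/2\}$ in the $(|x|,v)$-plane. One side carries $\beta$. Along the other three sides the old sheet passes under all the others, giving the braid $\sigma_1^{\varepsilon}\cdots\sigma_{d-1}^{\varepsilon}$ for a sign $\varepsilon$. Orient the rectangle so that $\sigma_1$ occurs with exponent $+1$ around its boundary. The boundary braid is then conjugate to $\sigma_1\beta'$, and by choosing $\beta$ we can make $\beta'$ any element of $\langle\sigma_2,\dots,\sigma_{d-1}\rangle$. Choose $\sigma_1\beta'=\delta_1\delta_2^{-1}$.

Fill a subdisc of the rectangle with a rescaled copy of $F_k^-$, and the remaining annulus with a homotopy of loops of configurations. Call the resulting piece $M'\subset\mathcal N$. It is positive away from the ramification in one tube $S^{n-2}\times F_k^-$, which lies over $1<|x|<2$. It misses $\mathcal W$.

To compare $M'$ with the flat sheet, note that neither depends on the part of $M$ outside $\mathcal N$. Identify $\Omega$ with a ball on which the linear action of $O(n-1)$ on $S^n$ rotates $x$. Extend $z=v$ to an invariant real section $M_0$ over $S^n$. This is an unknotted sphere. It meets $\mathcal N$, and hence also the complementary ball, in an unknotted disc.

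Replacing $M_0\cap\mathcal N$ by $M'$ gives an invariant submanifold $M_1$. Its quotient in $S^{n+2}/O(n-1)=D^4$ is $F_k^-$ with a collar added, which is an unknotted disc by Lemma 2(a). Thus $M_1$ is obtained by spinning an unknotted disc, and is an unknotted sphere. By the disc theorem for pairs, there is a diffeomorphism $(S^{n+2},M_0)\to(S^{n+2},M_1)$ equal to the identity on the common unknotted ball pair outside $\mathcal N$. This proves the case $b=0$.

**The general case.** Let $\kappa(v)$ be supported in $|v|<V$ and equal to $1$ on $|v|\le V-1$. Define a diffeomorphism $\Psi$ of the box by flowing along $\kappa(v)\partial_v$ for time $b(x,t)$. Extend it to a diffeomorphism of $\mathcal N$ by cutting off this time for $|t|\ge2$ and for $u\ge4u_0$, leaving it unchanged where $|t|\le 1$ and $u\le 3u_0$.

The map $\Psi$ carries the flat sheet to the given one. Conjugating the diffeomorphism found above by $\Psi$ shows that $\Psi(M')$ differs from the given sheet by a diffeomorphism of $\mathcal N$ fixed on the boundary.

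Since $M'$ misses $\mathcal W$, near each point of $M'$ the map $\Psi$ is an orientation-preserving diffeomorphism of the base times the identity of $\mathbb C$. It is the identity on the tube. So $\Psi(M')$ is the required piece. ∎

**Proof of Proposition I.** Let $m$ be the number of boxes in Lemma 6. Apply Lemma 7 to the $j$-th box with $k=k_j$. Each replacement stays in its own interval of levels. So it does not meet the other boxes, and the tubes are disjoint. ∎

## 6. Proofs of the main results

**Theorem A.** Apply Proposition I with $k_j=2^{m-j}+1$, and then Proposition II. The resulting covering has local model $(x,\zeta)\mapsto(x,\zeta^2)$ along its ramification locus, and $p$ embeds that locus. So the covering is simple, and its branch locus is a closed submanifold, co-oriented by $h$. ∎

**Theorem B.** By Hirsch's theorem $M$ immerses in $\mathbb R^{n+1}\subset S^n\times\mathbb R$. Take $u=0$, and run the proof of Theorem A with immersions in $S^n\times\mathbb C$ in place of embeddings, omitting Lemma 4.

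The conditions on double points and visibility served only to keep the piece being modified away from the rest of $M$, and they can now be dropped. A box or tube refers to the specified piece of $M$ inside it, and other sheets passing through are ignored. Tubes are disjoint as subsets of $M$.

Every step is then either a regular homotopy or the replacement of a compact piece of $M$ by a piece diffeomorphic to it rel boundary. So the source remains diffeomorphic to $M$, and the final map $p$ is the required covering.

For the converse, let $R$ be the ramification locus of such a covering. It is orientable, so it is the transverse zero set of a section $s$ of an oriented plane bundle $L$. For any connection, the map
$$(dp,\nabla s)\colon TM\to p^*TS^n\oplus L$$
is injective, and its cokernel is an oriented plane bundle. Both plane bundles are trivial when $H^2(M;\mathbb Z)=0$. Hence $TM$ is stably trivial. ∎

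**Corollary C.** Write $n=2j+1$, and let $\alpha$ be the standard contact form on $S^n$. In the coordinates $(y,\,z=re^{i\theta})$, the standard form on $S^{n+2}$ is a positive multiple of $\alpha+r^2d\theta$. The first complex coordinate $f$ defines the standard open book on each sphere, and on $S^{n+2}$ it is a positive multiple of $f\circ p$.

Use Theorem A, or Alexander's theorem if $n=1$, to braid $M$. Let $R$ be the ramification locus and $B$ the branch locus, co-oriented by $h$. By induction on $n$ and an isotopy of the base, we may assume that $B$ is a positive contact submanifold transverse to the binding and pages of $S^n$. Since $dp(TM)\supset TB$ along $R$, the submanifold $M$ is then transverse to the binding and pages of $S^{n+2}$.

Now rescale $z$ by $\epsilon$, as in [EF, §4]. For $\beta=p^*\alpha+\epsilon^2r^2d\theta$ on $M$,
$$\beta\wedge(d\beta)^j=p^*\big(\alpha\wedge(d\alpha)^j\big)+\epsilon^2\Big[p^*(d\alpha)^j\wedge r^2d\theta+2j\,p^*\big(\alpha\wedge(d\alpha)^{j-1}\big)\wedge r\,dr\wedge d\theta\Big].$$
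The first term is nonnegative, and positive off $R$. Along $R$, the first term in the bracket vanishes, and the second is positive because $h=(z-c)^2$. So $\beta$ is a positive contact form for small $\epsilon$. ∎
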